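\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\eb}{\bar\varepsilon}
\newcommand{\Op}{O_\prec}

\begin{document}

\title[White noise and the mKdV equation on the line]{Invariance of white noise for the modified KdV equation on the line via a Pitman-type transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modified Korteweg--de Vries (mKdV) equation is expected to preserve white noise, which lies just beyond the scaling-critical regularity. We construct the renormalised dynamics on the whole line, in both the focusing and the defocusing case, and show that they form a measure-preserving flow. The starting point is the treatment of the box-ball system by means of Pitman's transformation and a reversible carrier process. The B\"acklund transformation of the mKdV equation has the same form, and so preserves Wiener measure. We prove that its iterates, after an explicit deterministic translation, converge locally uniformly in space and time. The limit solves the equation in a pathwise weak sense, expressed as the motion of a curve.
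\end{abstract}

\maketitle

\section{Introduction}

The modified Korteweg--de Vries (mKdV) equation
\begin{equation}\label{mkdv}
\partial_tq+\partial_x^3q+\tfrac{3\sigma}{2}q^2\partial_xq=0
\end{equation}
is one of the basic integrable models of nonlinear waves. It is called focusing if $\sigma=1$, and defocusing if $\sigma=-1$. As it is Hamiltonian and conserves $\int q^2$, one expects it to leave Gaussian white noise invariant; see \cite{OQV} for evidence. The difficulty is to define the dynamics. The equation is well posed in $H^s(\R)$ for $s$ above the scaling-critical exponent $-\frac12$ \cite{HKV}. White noise belongs to $H^s_{loc}$ only for $s<-\frac12$, and it does not decay.

For the KdV equation, white noise is subcritical. Its invariance was proved on the circle by Quastel and Valk\'o \cite{QV} (see also \cite{Oh}), and on the line by Killip, Murphy and Vi\c{s}an \cite{KMV}; the latter flow has since been shown to be mixing \cite{ZL}. For the cubic Schr\"odinger equation, which has the same critical exponent as \eqref{mkdv}, a solution with white noise data on the circle is constructed in the recent preprint \cite{NLS}. As for \eqref{mkdv} itself, invariance of the Gibbs measure, whose samples are continuous functions, is due to Bourgain on the circle \cite{Bou}, and to Forlano, Killip and Vi\c{s}an on the line in the defocusing case \cite{FKV}. See also \cite{KM,LPSV} for low-regularity results in the periodic setting. To our knowledge, no dynamics for \eqref{mkdv} with white noise data on the line have been constructed, for either sign. We provide such a construction here.

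Our approach comes from the work of Croydon and Sasada on the box-ball system \cite{CS}, which builds on \cite{CKSS}. There, one time step is Pitman's transformation \cite{Pitman} of a path, $S\mapsto 2M-S$. A reflection-symmetric random configuration is invariant whenever the associated carrier process is reversible \cite[Theorem 1.1]{CS}, and this invariance is then carried through scaling limits \cite[Section 3]{CS}. To adapt this to \eqref{mkdv}, write
\[(\sn,\cs):=(\sin,\cos)\ \text{ if }\sigma=1,\qquad(\sn,\cs):=(\sinh,\cosh)\ \text{ if }\sigma=-1.\]
We encode $q$ by its primitive $W\in\Omega:=\{W\in C(\R,\R):W(0)=0\}$, so that white noise corresponds to two-sided Wiener measure $\PP$. For $\kappa>0$, a \emph{$\kappa$-carrier} of $W$ is a continuous function $u:\R\to\R$ such that
\begin{equation}\label{carrier}
u(x)-u(0)=W(x)-\kappa\int_0^x\sn u,\qquad\lim_{x\to-\infty}\int_x^0\cs u=\infty.
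\end{equation}
When $\sigma=1$, carriers are regarded modulo $2\pi$. We will see that $\PP$-almost every $W$ has a unique carrier. Setting $M(x):=\kappa\int_0^x\sn u$, we define
\[B_\kappa W:=2M-W=W-2(u-u(0)).\]
This is the classical B\"acklund transformation of \eqref{mkdv} \cite{Wadati}, known in the focusing case as the bicycle correspondence \cite{BLPT}. For smooth $W$ and large $\kappa$, it is formally a translation by $2/\kappa$ combined with the flow \eqref{mkdv} for time $2/(3\kappa^3)$. With $\theta_cW:=W(\cdot+c)-W(c)$, we therefore set
\[\tau_\kappa:=\frac{2}{3\kappa^3},\qquad c_\kappa:=\frac2\kappa+\frac{\sigma}{2\kappa^2},\qquad T_\kappa:=\theta_{c_\kappa}B_\kappa.\]
The second term of $c_\kappa$ is a renormalisation. It produces a translation at speed $3\sigma\kappa/4$, which agrees to leading order with $\frac{3\sigma}{2}\E (M')^2$. In effect, it replaces $q^2$ by $q^2-\E q^2$ in \eqref{mkdv}.

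Since the nonlinearity has no meaning for white noise, we need a different way to write the equation. We use the curve $(y,z)$ whose tangent is $(\cs v,\sn v)$, where $v$ is a carrier, and prescribe its normal velocity. That mKdV-type equations describe motions of curves goes back at least to \cite{GP}.

\begin{defn}\label{sol}
Let $\lambda>0$. A continuous map $t\mapsto W(\cdot,t)\in\Omega$ is a \emph{$\lambda$-solution} if there are continuous functions $v,y,z$ on $\R^2$ with the following properties. For each $t$, $v(\cdot,t)$ is the $\lambda$-carrier of $W(\cdot,t)$. We have $\partial_xy=\cs v$ and $\partial_xz=\sn v$, and $|y|\to\infty$ as $|x|\to\infty$, locally uniformly in $t$. Finally, for all $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{weak}
\frac{d}{dt}\int\varphi(y)\,z\cs v\,dx=\int\left(\lambda^2\varphi(y)(\cs v-1)-\varphi''(y)\cs v\right)\sn v\,dx.
\end{equation}
\end{defn}

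For smooth bounded $q=\partial_xW$ and large $\lambda$, this is equivalent to \eqref{mkdv} with $q^2$ replaced by $q^2$ minus a function of time; see Proposition \ref{smooth}. That is precisely the freedom used in renormalising. Our main result is as follows.

\begin{thm}\label{main}
Let $\sigma\in\{1,-1\}$, and let $W$ have law $\PP$.
\begin{enumerate}
\item[(a)] As $\kappa\to\infty$, the fields $W^\kappa(x,t):=(T_\kappa^{\lfloor t/\tau_\kappa\rfloor}W)(x)$ converge in probability, locally uniformly in $(x,t)\in\R^2$, to a continuous field $(\Phi_tW)(x)$.
\item[(b)] Each $\Phi_t$ preserves $\PP$ and commutes with translations. Moreover, $\Phi_0W=W$ and, for all $s,t\in\R$, $\Phi_{s+t}=\Phi_s\Phi_t$ almost surely.
\item[(c)] For each $\lambda>0$, $t\mapsto\Phi_tW$ is almost surely a $\lambda$-solution.
\end{enumerate}
\end{thm}

\begin{rem}
White noise of any other variance is covered by the scaling $q\mapsto rq(rx,r^3t)$. As in \cite{KMV}, the flow is obtained as the limit of a family of commuting, measure-preserving approximations. We do not prove uniqueness among all $\lambda$-solutions modulo translation, nor convergence of the solutions with mollified initial data.
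\end{rem}

Let us explain the main obstacle. Following \cite{KV,KMV}, one would like to compare $T_\kappa$ with $T_{\kappa'}$ using an observable whose increments, divided by the time step, converge as $\kappa\to\infty$. Here, however, the modes of frequency $\kappa$ transport the others with a random velocity whose spatial average over a unit interval is of order $\kappa^{1/2}$. Nor is there a finite conserved mass with which to remove this velocity. We therefore treat shape and position separately. The shape is measured in a moving coordinate, built from a carrier with the intermediate parameter $\kappa^{2/5}$, in which the transport cancels. The motion of this coordinate is then controlled by averaging over a distance $\kappa^{11/10}$. The mean of that motion is computed using the Burke property of the carrier, and this is what determines $c_\kappa$.

In Section \ref{discsec}, we establish the invariance and commutativity of the maps $B_\kappa$, together with some estimates for the carriers. Section \ref{stepsec} studies a single step of the dynamics, and Section \ref{limsec} passes to continuous time. Regarding notation, a prime denotes the derivative of a function of one variable. We let $\iota$ be either square root of $-\sigma$, so that $e^{\iota v}=\cs v+\iota\sn v$. The \emph{even} and \emph{odd} parts of a quantity $f+\iota g$ are $f$ and $g$. These are recovered by using both choices of $\iota$.

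\section{Discrete-time dynamics}\label{discsec}

In this section we show that the maps $B_\kappa$ preserve $\PP$ (Subsection \ref{invsec}) and commute (Subsection \ref{permsec}). We then collect the probabilistic estimates needed later (Subsection \ref{estsec}).

\subsection{The carrier process and invariance}\label{invsec}

Let $\pi_\kappa$ be the probability measure with density proportional to $\exp(2\sigma\kappa\cs u)$, on $\R/2\pi\mathbb{Z}$ if $\sigma=1$ and on $\R$ if $\sigma=-1$. Write $m_\kappa:=\int\cs u\,d\pi_\kappa$, which is strictly positive.

\begin{lem}\label{carlem}
Each $W\in\Omega$ has at most one $\kappa$-carrier. Under $\PP$, the carrier $u$ exists almost surely, and is a stationary reversible diffusion with marginal $\pi_\kappa$. Moreover, $u(x)$ is a function of the increments of $W$ on $(-\infty,x]$.
\end{lem}
\begin{proof}
The difference $d=u_1-u_2$ of two carriers satisfies $d'=-2\kappa\cs(\frac{u_1+u_2}2)\sn(\frac d2)$. If $\sigma=1$, this gives
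\[\left(\sin\tfrac d2\right)'=-\tfrac\kappa2(\cos u_1+\cos u_2)\sin\tfrac d2.\]
If $\sigma=-1$, it gives $|\tanh\frac d4|'\leq-\kappa|\tanh\frac d4|$. In either case, integrating from $-\infty$ shows that the carriers agree. The same argument applies on any half-line $(-\infty,x]$.

The diffusion with generator $\frac12\partial_u^2-\kappa\sn u\,\partial_u$ is ergodic, and reversible with respect to $\pi_\kappa$. Take its two-sided stationary version, lifted to $\R$ if $\sigma=1$, and define $W$ by the first equation of \eqref{carrier}. Then $W$ has law $\PP$, and the second condition holds by the ergodic theorem. Finally, two conditionally independent copies of $u|_{(-\infty,x]}$, given the increments of $W$ on that half-line, coincide by uniqueness. This proves the last claim.
\end{proof}

The next result is the counterpart of \cite[Theorem 1.1]{CS}. Brownian results of this kind appear in \cite{MY,OCY}, and the independence argument is as in \cite[Section 2]{CS2}.

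\begin{prop}\label{burke}
The map $B_\kappa$ preserves $\PP$, commutes with translations, and is almost surely invertible. If $u$ is the $\kappa$-carrier of $W$ and $\tilde v$ is the $\lambda$-carrier of $B_\kappa W$, then $u(x)$ and $\tilde v(x)$ are independent for each $x$.
\end{prop}
\begin{proof}
Let $\mathcal{R}W(x):=-W(-x)$. By reversibility, $\hat u(x):=u(-x)$ has the same law as $u$. It is thus the carrier of the Brownian motion
\[\hat u(x)-\hat u(0)+\kappa\int_0^x\sn\hat u=W(-x)-2M(-x)=\mathcal{R}B_\kappa W(x).\]
Since $\mathcal{R}$ preserves $\PP$, so does $B_\kappa$. We also find that $B_\kappa\mathcal{R}B_\kappa W=\mathcal{R}W$, and so $B_\kappa^{-1}=\mathcal{R}B_\kappa\mathcal{R}$. Commutation with translations follows from uniqueness of the carrier. By Lemma \ref{carlem} applied to $\hat u$, the variable $u(x)$ is a function of the increments of $B_\kappa W$ on $[x,\infty)$, whereas $\tilde v(x)$ is a function of those on $(-\infty,x]$.
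\end{proof}

\subsection{Permutability}\label{permsec}

Let $0<\lambda<\kappa$ and $\e:=\lambda/\kappa$. Let $u$ and $v$ be the $\kappa$- and $\lambda$-carriers of $W$, let $\tilde v$ be the $\lambda$-carrier of $B_\kappa W$, and set
\[a:=v-u,\qquad b:=\tilde v+u.\]
By \eqref{carrier}, both functions are $C^1$, with
\begin{equation}\label{ab}
a'=\kappa\sn u-\lambda\sn v,\qquad b'=\kappa\sn u-\lambda\sn\tilde v.
\end{equation}
The following is Bianchi's permutability theorem. We include a proof, as we must check that it respects the condition at $-\infty$.

\begin{lem}\label{perm}
Almost surely, $B_\kappa B_\lambda W=B_\lambda B_\kappa W$,
\begin{equation}\label{mob}
(1-\e e^{\iota a})(1+\e e^{\iota b})=1-\e^2,
\end{equation}
and
\begin{equation}\label{delta}
e^{\iota\tilde v}-e^{\iota v}=\delta',\qquad\text{where}\quad\delta:=\frac2\lambda\log\frac{1-\e e^{\iota a}}{1-\e}-\frac2\kappa.
\end{equation}
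\end{lem}
\begin{proof}
Write $U=e^{\iota u}$ and $B=e^{\iota b}$. We reverse the order of the definitions. Let $a$ be a continuous real function with $e^{\iota a}=(B+\e)/(1+\e B)$, which is \eqref{mob}, and set $v:=a+u$. We check that $v$ is the $\lambda$-carrier of $W$. The equation for $b'$ reads
\[\frac{2\iota b'}{\kappa}=\frac{U(B+\e)}{B}-\frac{1+\e B}{U}.\]
Hence
\[\delta'=-\frac2\lambda\big(\log(1+\e B)\big)'=\frac BU-\frac{U(B+\e)}{1+\e B}=e^{\iota\tilde v}-e^{\iota v}.\]
The odd part of this identity is $\lambda(\sn\tilde v-\sn v)=(a-b)'$. So $a'=\kappa\sn u-\lambda\sn v$, and $v$ satisfies the first equation of \eqref{carrier} with parameter $\lambda$. If $\sigma=1$, the even part shows that $\cs\tilde v-\cs v$ has a bounded primitive, which gives the second condition. If $\sigma=-1$, that condition is automatic.

Next, set $\tilde u:=b-v$. From \eqref{mob} we have $e^{\iota(b-a)}-1=\e(e^{\iota b}-e^{-\iota a})$, and so
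\[\kappa(e^{\iota\tilde u}-e^{-\iota u})=\lambda(e^{\iota\tilde v}-e^{-\iota v}).\]
The odd part gives $b'=\lambda\sn v-\kappa\sn\tilde u$, and the even part gives $\kappa(\cs\tilde u-\cs u)=\lambda(\cs\tilde v-\cs v)$. Together these show that $\tilde u$ is the $\kappa$-carrier of $B_\lambda W$. Both compositions therefore equal $W-2(b-b(0))$.
\end{proof}

\begin{rem}\label{sym}
The identities \eqref{ab}--\eqref{delta} are unchanged if we replace $(\kappa,u,v,\tilde v)$ by $(-\kappa,-u,\tilde v,v)$. This exchanges $a$ with $b$, and changes the signs of $\delta$ and $\tau_\kappa$.
\end{rem}

A \emph{$\lambda$-curve} of $W$ is a function $w=y+\iota z$ with $y'=\cs v$ and $z'=\sn v$. It is determined by $W$ up to additive constants. By \eqref{delta}, $w+\delta$ is a $\lambda$-curve of $B_\kappa W$. We may thus extend $T_\kappa$ to an invertible map on pairs $(W,w)$, by sending $w$ to
\begin{equation}\label{ext}
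x\mapsto(w+\delta)(x+c_\kappa).
\end{equation}

\begin{lem}\label{closed}
For $\kappa,\kappa'>\lambda$, the extended maps $T_\kappa$ and $T_{\kappa'}$ commute almost surely.
\end{lem}
\begin{proof}
The change in $w$ under one step is a translation-covariant, integrable field that depends only on $W$. By Lemma \ref{perm}, the two orders of composition give curves of the same path, and so these curves differ by a constant. This constant is a translation-invariant function of $W$, and is deterministic by ergodicity. Its mean is zero because $T_\kappa$ and $T_{\kappa'}$ preserve $\PP$.
\end{proof}

\subsection{Estimates for the carriers}\label{estsec}

From now on, $\lambda>0$ is fixed and $\kappa$ is large. Following \cite{EKY}, we write $X\prec Z$, or $X=\Op(Z)$, if for all $\eta,K>0$ we have
\[\PP(|X|>\kappa^\eta Z)\leq\kappa^{-K}\]
for large $\kappa$. By stationarity and a union bound, such an estimate for the supremum of a field over $[0,1]$ extends to $|x|\leq\kappa^4$. It also holds simultaneously for polynomially many paths that each have law $\PP$. We will use both extensions without comment.

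\begin{lem}\label{size}
If $\lambda\leq\Lambda\leq2\kappa$ and $v$ is the $\Lambda$-carrier, then $\sup_{[0,1]}|\cs v-1|\prec\Lambda^{-1}$.
\end{lem}
\begin{proof}
Let $V:=\Lambda|\cs v-1|$. The density of $\pi_\Lambda$ is proportional to $e^{-2V}$, so every moment of $V(0)$ is bounded uniformly in $\Lambda$. By It\^o's formula,
\[dV=\Lambda\sn v\,dW+\Lambda\left(\tfrac12\cs v-\Lambda\sn^2v\right)dx.\]
The drift and the rate of quadratic variation are both $O(\Lambda(1+V)^2)$. By stationarity and the Burkholder--Davis--Gundy inequality, all moments of $\sup_{[0,1/\Lambda]}V$ are bounded uniformly. A union bound completes the proof.
\end{proof}

In particular, $\sn v\prec\Lambda^{-1/2}$ and $e^{\pm\iota v}\prec1$. If $\Lambda\geq\kappa^{1/3}$, we always choose the representative of $v$ for which $v\prec\Lambda^{-1/2}$ on $|x|\leq\kappa^4$.

\begin{lem}\label{conc}
Let $\Lambda\geq\kappa^{1/3}$, and let $u,v$ be carriers of $W$ with parameters in $[\Lambda,2\kappa]$. Let $H$ be a function of $(u(x),v(x))$ whose second moment, and whose Lipschitz constant on $[-\frac12,\frac12]^2$, are polynomially bounded in $\kappa$. Suppose that $\sup_{[0,1]}|H|\prec Z$, where $Z$ is deterministic and $1/Z$ is polynomially bounded. Then, for $0\leq\ell\leq L$ and $1\leq L\leq\kappa^2$,
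\[\int_0^\ell(H-\E H)\,dx\prec Z(L/\Lambda)^{1/2}.\]
\end{lem}
\begin{proof}
Fix a small $\eta>0$, and set $r=\kappa^\eta/\Lambda$. For each $x$, solve the two carrier equations on $[x-r,x]$ starting from $0$, and evaluate $H$ at the values reached at $x$. Call the result $\bar H(x)$, replacing it by $0$ if these values lie outside $[-\frac12,\frac12]^2$ or if its modulus exceeds $\kappa^\eta Z$. Then $\bar H$ is stationary, bounded by $\kappa^\eta Z$, and $r$-dependent.

Since $\cs\geq\frac12$ on $[-\frac12,\frac12]$, solutions of the carrier equation in this interval approach each other exponentially, at rate at least $\Lambda/2$. Lemma \ref{size} thus gives $\sup_{[0,L]}|H-\bar H|\prec\kappa^{-K}$ for every $K$. The Cauchy--Schwarz inequality gives the same bound for $\E H-\E\bar H$. It remains to split $[0,\ell]$ into blocks of length $r$, and to apply Hoeffding's inequality to the even and odd blocks separately.
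\end{proof}

\section{One step of the dynamics}\label{stepsec}

We now describe the effect of one step, up to errors that are $o(\tau_\kappa)$. Subsection \ref{shapesec} concerns the shape of the curves, and Subsection \ref{driftsec} their position. Throughout, we write
\[h=2/\kappa,\qquad\tau=\tau_\kappa,\qquad\e=\lambda/\kappa,\qquad\eb=\Lambda/\kappa,\]
where the second parameter satisfies either $\Lambda=\lambda$ or $\Lambda\asymp\kappa^{2/5}$. The carriers of $W$ with parameters $\kappa,\Lambda,\lambda$ are denoted $u,v,v_\lambda$, and we set
\[a=v-u,\qquad C=\cs a,\qquad A=e^{\iota(v_\lambda-u)}.\]
Let $w$ be a $\lambda$-curve, with increment $\delta$ as at \eqref{delta}. Let $y$ be the even part of a $\Lambda$-curve, and $\alpha$ the even part of its increment. By Lemma \ref{size} and \eqref{ab},
\begin{equation}\label{sizes}
\cs u-1\prec\kappa^{-1},\quad A^{\pm1}\prec1,\quad A'\prec\kappa^{1/2},\quad C-1\prec\Lambda^{-1},\quad C'\prec(\kappa/\Lambda)^{1/2}.
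\end{equation}

\subsection{Motion of the curves}\label{shapesec}

We begin with some exact identities. Write $A_+=(A+A^{-1})/2$. The first equation of \eqref{ab} is a linear relation between $\sn u$, $\cs u$ and the derivative of $v_\lambda-u$. Using it to eliminate $\sn u$ from $w'=A(\cs u+\iota\sn u)$ gives
\[w'=P\cs u+\frac{A'}{\kappa(1-\e A_+)},\qquad P:=\frac{A-\e}{1-\e A_+}.\]
The even parts of this identity and of \eqref{delta}, taken with parameter $\Lambda$, are
\begin{equation}\label{yid}
y'=p\cs u+\frac{C'}{\kappa(1-\eb C)},\qquad p:=\frac{C-\eb}{1-\eb C},\qquad\alpha=\frac1\Lambda\log\frac{1+\eb^2-2\eb C}{(1-\eb)^2}-h.
\end{equation}
Consequently, $(w+\frac12\delta)'=P\cs u+\rho A'$ and $(y+\frac12\alpha)'=p\cs u+r(C)C'$, where
\[\rho:=\frac1\kappa\left(\frac1{1-\e A_+}-\frac1{1-\e A}\right),\qquad r(C):=\frac1\kappa\left(\frac1{1-\eb C}-\frac1{1+\eb^2-2\eb C}\right).\]
We expand these quantities in $\e$ and $\eb$. We use \eqref{sizes}, and the fact that $\alpha+hC$, $\alpha+hp$ and $p-C$ all vanish when $C=1$. With $k(A):=\frac14(A^3+3A^{-1})-1$, the result is
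\begin{equation}\label{taylor}
\begin{aligned}
\delta&=-hA+\Op(\kappa^{-2}),&\alpha&=-hC+\Op(\kappa^{-2}),\\
\delta'&=-hA'+\Op(\kappa^{-3/2}),&\alpha'&=-hC'+\Op(\Lambda^{1/2}\kappa^{-3/2}),\\
P&=A+\Op(\kappa^{-1}),&p&=C+\Op(\kappa^{-1}),\\
\delta+hP&=-\tau\lambda^2k(A)+\Op(\kappa^{-4}),\quad&\alpha+hp&=-\tau\Lambda^2(C^3-1)+\Op(\Lambda^2\kappa^{-4}),\\
\rho&=\tfrac{\lambda}{2\kappa^2}(A^{-1}-A)+\Op(\kappa^{-3}),\quad&r(C)&=-\Lambda\kappa^{-2}C+\Op(\Lambda^2\kappa^{-3}).
\end{aligned}
\end{equation}

Let $\varphi\in C_c^\infty(\R)$ satisfy $\|\varphi\|_{C^2}\leq1$. Let $I\subseteq[-\kappa^4,\kappa^4]$ be an interval of length $|I|\geq1$, at whose endpoints $y$ is at distance at least $1$ from the support of $\varphi$. We consider
\[\mathcal{O}:=\int_I\varphi(y)\,w\,y'\,dx,\]
and write $\tilde{\mathcal{O}}$ for the same integral formed from $y+\alpha$ and $w+\delta$. The estimates in this subsection are deterministic consequences of the bounds in Lemma \ref{size}. They therefore hold simultaneously for all $\varphi$ and $I$, and for all choices of the additive constants in $y$ and $w$.

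\begin{lem}\label{raw}
Up to an error $\Op(|I|\Lambda\kappa^{-1/2})$, the ratio $(\tilde{\mathcal{O}}-\mathcal{O})/\tau$ equals
\begin{equation}\label{rawexp}
\begin{aligned}
&\int_I\varphi(y)\left(\Lambda^2(C^3-1)A-\lambda^2k(A)C+3\Lambda ACC'+\tfrac{3\lambda}2C(A^{-1}-A)A'\right)dx\\
&\qquad+\int_I\varphi'(y)\,C(CA'-AC')\,dx.
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
For $|s|\leq\frac12$, set $y_s=y+(s+\frac12)\alpha$ and $w_s=w+(s+\frac12)\delta$. Integration by parts gives
\[\frac d{ds}\int_I\varphi(y_s)w_sy_s'\,dx=\int_I\varphi(y_s)(\delta y_s'-\alpha w_s')\,dx=\int_I\varphi(y_s)(N_0+sN_1)\,dx,\]
where
\[N_0=(\delta p-\alpha P)\cs u+\delta r(C)C'-\alpha\rho A',\qquad N_1=\delta\alpha'-\alpha\delta'.\]
Writing $\delta p-\alpha P=(\delta+hP)p-(\alpha+hp)P$, we obtain from \eqref{taylor} that
\begin{align*}
(\delta p-\alpha P)\cs u&=\tau\left(\Lambda^2(C^3-1)A-\lambda^2k(A)C\right)+\Op(\tau\Lambda^2\kappa^{-1}),\\
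\delta r(C)C'&=3\tau\Lambda ACC'+\delta\,(R(C))'+\Op(\tau\Lambda^{1/2}\kappa^{-1/2}),\\
-\alpha\rho A'&=\tfrac32\tau\lambda C(A^{-1}-A)A'+\Op(\tau\kappa^{-1/2}),\\
\tfrac1{12}\alpha N_1&=\tau C(CA'-AC')+\Op(\tau\Lambda^{1/2}\kappa^{-1/2}).
\end{align*}
Here $R(C):=\int_1^C(r(\xi)+\Lambda\kappa^{-2}\xi)\,d\xi\prec\tau\Lambda$. We also have $N_0\prec\tau(\Lambda\kappa)^{1/2}$ and $N_1\prec\kappa^{-3/2}$.

Now integrate over $s$, using
\[\int\varphi(y_s)\,ds=\varphi(y)+O(\alpha),\qquad\int s\varphi(y_s)\,ds=\tfrac1{12}\alpha\varphi'(y)+O(\alpha^2).\]
As $\alpha\prec\kappa^{-1}$ and $\Lambda\leq\kappa^{1/2}$, all the errors so far are acceptable. Finally, $(\varphi(y)\delta)'\prec\kappa^{-1/2}$. Integrating by parts thus shows that the term containing $R$ contributes $\Op(|I|\tau\Lambda\kappa^{-1/2})$.
\end{proof}

When the two parameters agree, we recover the right-hand side of \eqref{weak}.

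\begin{cor}\label{same}
If $\Lambda=\lambda$ and $w=y+\iota z$, then the odd part of $(\tilde{\mathcal{O}}-\mathcal{O})/\tau$ is
\[\int_I\left(\lambda^2\varphi(y)(\cs v-1)-\varphi''(y)\cs v\right)\sn v\,dx+\Op(|I|\kappa^{-1/2}).\]
\end{cor}
\begin{proof}
In this case $A=e^{\iota a}$ and $C'=(A-A^{-1})A'/(2A)$, so the third and fourth terms of \eqref{rawexp} cancel. The odd part of $k(A)$ is $(C^2-1)\sn a$, and $C(CA'-AC')=\iota(\sn a)'$. The odd part of \eqref{rawexp} is therefore
\[\int_I\left(\lambda^2\varphi(y)(C-1)\sn a+\varphi'(y)(\sn a)'\right)dx.\]
Integrate the last term by parts, and then replace $a$ by $v$, using $u\prec\kappa^{-1/2}$.
\end{proof}

When $\Lambda$ is large, we only need to know that the leading term does not depend on $\kappa$.

\begin{cor}\label{diff}
Suppose $\Lambda\asymp\kappa^{2/5}$ and $|I|=O(1)$. There is a functional $\Psi$ of $(y,v,v_\lambda)$, which depends on $\varphi,\lambda,\Lambda$ but not on $\kappa$, such that $\Psi\prec\Lambda$ and
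\[\tilde{\mathcal{O}}-\mathcal{O}=\tau\Psi+\Op(\tau\kappa^{-1/10}),\qquad\tilde\Psi-\Psi\prec\kappa^{-1/10}.\]
Here $\tilde\Psi$ is the value of $\Psi$ after the step. The functional is unchanged when its arguments and $I$ are translated together.
\end{cor}
\begin{proof}
Let $d:=v_\lambda-v$. This function does not involve $\kappa$, and $d'=\Lambda\sn v-\lambda\sn v_\lambda\prec\Lambda^{1/2}$. Substitute $A=e^{\iota d}e^{\iota a}$ and $C=\cs a$ into \eqref{rawexp}. We obtain a finite sum of integrals of the following types:
\begin{enumerate}
\item[(i)] $\Lambda^2\int_I\Theta G(a)\,dx$, with $G(0)=G'(0)=0$;
\item[(ii)] $\Lambda\int_I\Theta G(a)a'\,dx$, with $G(0)=0$;
\item[(iii)] $\int_I\Theta G(a)a'\,dx$;
\item[(iv)] $\int_I\Theta G(a)\,dx$ and $\int_I\Theta G(a)d'\,dx$.
\end{enumerate}
Each $G$ is an entire function independent of $\kappa$ and $\Lambda$. Each $\Theta$ is $\varphi(y)e^{\iota jd}$ or $\varphi'(y)e^{\iota jd}$ for an integer $|j|\leq3$, so that $\Theta\prec1$ and $\Theta'\prec\Lambda^{1/2}$. In (ii) and (iii), we rewrite the integral as $-\int_I\Theta'\hat G(a)\,dx$, where $\hat G$ is the primitive of $G$ that vanishes at $0$. We then define $\Psi$ by replacing $a$ with $v$ in every term. Since $v\prec\Lambda^{-1/2}$, we have $\Psi\prec\Lambda$.

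Recall that $v-a=u\prec\kappa^{-1/2}$. In (ii), the replacement costs $\Op(\Lambda\cdot\Lambda^{1/2}\cdot\Lambda^{-1/2}\kappa^{-1/2})$. In (iii) and (iv), it costs $\Op(\Lambda^{1/2}\kappa^{-1/2})$. For (i), we use $\kappa\sn u=a'+\Lambda\sn v$ to write
\[G(v)-G(a)=G'(a)\sn u+\Op(\kappa^{-1})=\kappa^{-1}(G(a))'+\Op(\kappa^{-1}).\]
After an integration by parts, the cost is $\Op(\Lambda^2\kappa^{-1})$. All these errors are $\Op(\kappa^{-1/10})$, which proves the expansion.

The argument has used only the identities \eqref{ab}--\eqref{delta} and the bounds of Lemma \ref{size}. The latter also hold for $B_\kappa W$. By Remark \ref{sym}, we may thus apply it to the inverse step, obtaining $\mathcal{O}-\tilde{\mathcal{O}}=-\tau\tilde\Psi+\Op(\tau\kappa^{-1/10})$. Adding the two expansions gives the bound on $\tilde\Psi-\Psi$.
\end{proof}

\subsection{Drift of the moving coordinate}\label{driftsec}

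In this subsection, $\Lambda\asymp\kappa^{2/5}$ and $L\asymp\kappa^{11/10}$, and we write $m=m_\Lambda$. We first compute the mean change of $y$ under $T_\kappa$, which is $c_\kappa m+\E\alpha$.

\begin{lem}\label{mean}
There is a constant $\beta_\Lambda=O(\Lambda)$, independent of $\kappa$, such that
\[c_\kappa m+\E\alpha=\tau\left(\beta_\Lambda+O(\kappa^{-1/5})\right).\]
\end{lem}
\begin{proof}
Let $\tilde v$ be the $\Lambda$-carrier of $B_\kappa W$, and set $X=\cs(u+\tilde v)-1$. By \eqref{mob} and \eqref{yid},
\[\alpha=-h-\frac1\Lambda\log\left(1+\frac{2\eb X}{(1+\eb)^2}\right)=-h\left(1+\frac{X}{(1+\eb)^2}-\frac{\eb X^2}{(1+\eb)^4}+O(\eb^2|X|^3)\right).\]
Since $\E|X|^3=O(\Lambda^{-3})$, the last term contributes $O(\tau/\Lambda)$ to the mean.

By Proposition \ref{burke}, $u$ and $\tilde v$ are independent, with the symmetric laws $\pi_\kappa$ and $\pi_\Lambda$. Laplace's method gives, for a constant $\gamma$,
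\[m_\kappa=1-\frac{\sigma}{4\kappa}+\frac{\gamma}{\kappa^2}+O(\kappa^{-3}),\quad\E\sn^2u=\frac1{2\kappa}+O(\kappa^{-2}),\quad\E(\cs u-1)^2=O(\kappa^{-2}).\]
Write $\mu=m-1=O(\Lambda^{-1})$ and $\nu=\E(\cs\tilde v-1)^2=O(\Lambda^{-2})$. The addition formula for $\cs$ then yields
\[\E X=\mu-\frac{\sigma m}{4\kappa}+\frac{\gamma m}{\kappa^2}+O(\kappa^{-3}),\qquad\E X^2=\nu+\frac{\nu_1}{\kappa}+O(\kappa^{-2}),\]
where $\nu_1=O(\Lambda^{-1})$ depends only on $\Lambda$. Collecting powers of $\kappa$, we find that
\[\E\alpha=-\frac{2m}{\kappa}+\frac1{\kappa^2}\left(\frac{\sigma m}{2}+2\Lambda(2\mu+\nu)\right)+\tau\beta_\Lambda+O\left(\frac\tau\Lambda+\frac{\tau\Lambda^2}{\kappa}\right),\]
with $\beta_\Lambda=-3(\gamma m+\frac12\sigma m\Lambda+3\Lambda^2\mu-\Lambda\nu_1+4\Lambda^2\nu)$.

Applying the generator of the carrier to $\cs$, stationarity gives $\E\sn^2\tilde v=m/(2\Lambda)$. Hence $2\mu+\nu=\E\cs^2\tilde v-1=-\sigma m/(2\Lambda)$. The first two terms of $\E\alpha$ thus sum to $-c_\kappa m$.
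\end{proof}

\begin{prop}\label{drift}
Under the map \eqref{ext}, the average $\bar y:=L^{-1}\int_0^Ly\,dx$ changes by $\tau\beta_\Lambda+\Op(\tau\kappa^{-1/20})$. Moreover,
\begin{equation}\label{flat}
y(0)-\bar y+\tfrac12mL\prec\kappa^{-1/20}.
\end{equation}
\end{prop}
\begin{proof}
By Lemmas \ref{size} and \ref{conc}, $\int_0^\ell(\cs v-m)\,dx\prec(L/\Lambda^3)^{1/2}\asymp\kappa^{-1/20}$ for $\ell\leq L$. A union bound over integer $\ell$, together with Lemma \ref{size}, makes this uniform in $\ell$. Averaging over $\ell$ gives \eqref{flat}.

Since $\cs v-1\prec\Lambda^{-1}$ and $\alpha+h\prec(\kappa\Lambda)^{-1}$, the change in $\bar y$ is
\[\frac1L\int_0^L\big(y(x+c_\kappa)-y(x)+\alpha(x+c_\kappa)\big)\,dx=\frac1L\int_0^L(c_\kappa\cs v+\alpha)\,dx+\Op\left(\frac1{\kappa^2\Lambda L}\right).\]
The error is $\Op(\tau\kappa^{-1/2})$. By \eqref{yid}, $\cs v=p\cs u+Q'$, where $Q:=-\Lambda^{-1}\log\frac{1-\eb C}{1-\eb}$. Therefore
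\[c_\kappa\cs v+\alpha=\frac{\sigma}{2\kappa^2}+hQ'+h(\cs u-1)+H,\]
where
\[H:=h(\cs u-1)(p-1)+(\alpha+hp)+\frac{\sigma}{2\kappa^2}(\cs v-1)\prec\frac1{\kappa^2\Lambda}\]
by \eqref{taylor}. All these quantities have polynomially bounded second moments. In the defocusing case, this uses $1-\eb C>(1-\eb^2)/2$, which follows from \eqref{mob}.

We now bound the deviation of each average over $[0,L]$ from its mean. The term $hQ'$ has mean zero by stationarity. As $Q\prec(\kappa\Lambda)^{-1}$, its average is $\Op(\tau\kappa^{-1/2})$. For $h(\cs u-1)$, Lemma \ref{conc}, applied with $\kappa$ in place of $\Lambda$, gives a deviation
\[\Op\big(\kappa^{-2}(\kappa L)^{-1/2}\big)=\Op(\tau\kappa^{-1/20}).\]
For $H$, the same lemma gives $\Op(\kappa^{-2}\Lambda^{-3/2}L^{-1/2})=\Op(\tau\kappa^{-3/20})$. The result now follows from Lemma \ref{mean}.
\end{proof}

\section{Continuous-time dynamics}\label{limsec}

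In Subsection \ref{convsec}, we prove parts (a) and (b) of Theorem \ref{main}, and in Subsection \ref{eqsec} we prove part (c). Subsection \ref{smoothsec} relates Definition \ref{sol} to \eqref{mkdv}.

\subsection{Convergence of the iterates}\label{convsec}

Start from the $\lambda$-curve of $W$ that vanishes at $0$. Let $w^\kappa(\cdot,t)=y^\kappa(\cdot,t)+\iota z^\kappa(\cdot,t)$ be its image under the $\lfloor t/\tau_\kappa\rfloor$-th power of the extended map $T_\kappa$.

\begin{prop}\label{cauchy}
For every $t_0>0$, uniformly in $\kappa'\in[\kappa,2\kappa]$,
\[\sup_{|t|\leq t_0}\ \sup_{|x|\leq\kappa}\left(|w^\kappa-w^{\kappa'}|+|\partial_xw^\kappa-\partial_xw^{\kappa'}|\right)\prec\kappa^{-1/260}.\]
\end{prop}
\begin{proof}
The field $w^\kappa-w^{\kappa'}$ is stationary in $x$, and is piecewise constant in $t$ with $O(\kappa^3)$ pieces. It is therefore enough to consider a fixed $t$ and $|x|\leq1$. Set $\Lambda=\kappa^{2/5}$ and $L=\kappa^{11/10}$.

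For $(i,j)\in\mathbb{Z}^2$, apply $T_\kappa^iT_{\kappa'}^j$ to the initial pair $(W,w)$. By Lemma \ref{closed}, the order of the steps is immaterial. By Proposition \ref{burke}, the resulting path has law $\PP$. Choose a nearest-neighbour route in $\mathbb{Z}^2$ from $(\lfloor t/\tau_\kappa\rfloor,0)$ to $(0,\lfloor t/\tau_{\kappa'}\rfloor)$, with $n=O(\kappa^3)$ steps, along which
\[i\tau_\kappa+j\tau_{\kappa'}=t+O(\tau_\kappa).\]
Let $w_0,\dots,w_n$ be the $\lambda$-curves met along this route, so that $w_0=w^\kappa(\cdot,t)$ and $w_n=w^{\kappa'}(\cdot,t)$. Let $s_l\in\{\pm\tau_\kappa,\pm\tau_{\kappa'}\}$ be the change in $i\tau_\kappa+j\tau_{\kappa'}$ between vertices $l$ and $l+1$. The partial sums of $(s_l)$ are $O(\tau_\kappa)$, and $\sum|s_l|=O(1)$.

Let $y_0$ be the even part of a $\Lambda$-curve at the first vertex, chosen with $y_0(0)=0$. Define $y_1,\dots,y_n$ by following the route with the maps \eqref{ext} or their inverses. Proposition \ref{drift} gives
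\[\bar y_n-\bar y_0=\beta_\Lambda\sum_ls_l+\Op(\kappa^{-1/20})\prec\kappa^{-1/20}.\]
By \eqref{flat}, it follows that $y_n(0)\prec\kappa^{-1/20}$. Since $y_l'=1+\Op(\Lambda^{-1})$, we conclude that
\begin{equation}\label{ends}
\sup_{|x|\leq3}\big(|y_0(x)-x|+|y_n(x)-x|\big)\prec\kappa^{-1/20}.
\end{equation}

Next, let $\varphi$ be supported in $[-2,2]$, with $\|\varphi\|_{C^2}\leq1$. Each step changes $y_l(0)$ by $\Op(\kappa^{-1})$, so $y_l(0)\prec\kappa^2$ for all $l$. Within $|x|\leq\kappa^3$, the function $\varphi(y_l)$ is thus supported on an interval of length $O(1)$, far from the endpoints. Let $\mathcal{O}_l$ and $\Psi_l$ be the quantities of Corollary \ref{diff} for an interval surrounding this support. They do not depend on the choice of that interval, and are not affected by the translations in $T_\kappa$ and $T_{\kappa'}$. Hence
\[\mathcal{O}_{l+1}-\mathcal{O}_l=s_l\Psi_l+\Op(\tau_\kappa\kappa^{-1/10}),\qquad\Psi_{l+1}-\Psi_l\prec\kappa^{-1/10},\qquad\Psi_l\prec\Lambda.\]
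Summation by parts now gives
\[\mathcal{O}_n-\mathcal{O}_0\prec\tau_\kappa\left(n\kappa^{-1/10}+\Lambda\right)\prec\kappa^{-1/10}.\]
Changing variables, $\mathcal{O}_l=\int\varphi(\xi)w_l(y_l^{-1}(\xi))\,d\xi$. As $w_l'\prec1$, we deduce from \eqref{ends} that $f:=w_n-w_0$ satisfies
\begin{equation}\label{tested}
\int\varphi f\,dx\prec\kappa^{-1/20}\|\varphi\|_{C^2},
\end{equation}
simultaneously for all smooth $\varphi$ supported in $[-2,2]$.

Finally, by \eqref{carrier} and the H\"older continuity of Brownian motion, the $\frac13$-H\"older norm of $f'$ on $[-2,2]$ is $\Op(1)$. Apply \eqref{tested} to a mollifier of width $r$ and to its derivative. This yields
\[\sup_{[-1,1]}(|f|+|f'|)\prec r^{1/3}+\kappa^{-1/20}r^{-4}.\]
Taking $r=\kappa^{-3/260}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
Let $v^\kappa(\cdot,t)$ be the $\lambda$-carrier of $W^\kappa(\cdot,t)$, so that $\partial_xw^\kappa=e^{\iota v^\kappa}$. By Proposition \ref{cauchy} and the Borel--Cantelli lemma, $w^\kappa$ and $e^{\iota v^\kappa}$ converge almost surely along $\kappa\in2^{\mathbb{N}}$, locally uniformly in $(x,t)$, for both choices of $\iota$. Comparing a general $\kappa$ with a neighbouring power of two gives convergence in probability as $\kappa\to\infty$.

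The jumps in time of $w^\kappa$ and $e^{\iota v^\kappa}$ are $\Op(\kappa^{-1/3})$ on compact sets. This follows from \eqref{mob}, \eqref{delta} and the H\"older continuity of the carriers. The limits are therefore continuous, and may be written $w=y+\iota z$ and $e^{\iota v}$, with $v$ continuous. Since
\[W^\kappa(x,t)=v^\kappa(x,t)-v^\kappa(0,t)+\lambda\int_0^x\sn v^\kappa(\xi,t)\,d\xi,\]
part (a) follows.

Each $\Phi_t$ is a limit in probability of maps that preserve $\PP$ and commute with translations, and so has the same properties. Suppose measure-preserving maps $F_n$ and $G_n$ converge in probability to $F$ and $G$. Then the distance between $F_nG_n$ and $FG_n$ has the same law as that between $F_n$ and $F$, while $FG_n\to FG$ in probability by Lusin's theorem. Thus $F_nG_n\to FG$. As $\lfloor s/\tau_\kappa\rfloor+\lfloor t/\tau_\kappa\rfloor$ is within one of $\lfloor(s+t)/\tau_\kappa\rfloor$, this gives the group property.
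\end{proof}

\subsection{The equation}\label{eqsec}

To pass to the limit in Corollary \ref{same}, we must confine the integrals to a fixed interval. We work along $\kappa\in2^{\mathbb{N}}$.

\begin{lem}\label{local}
There is a constant $c>0$ with the following property. Given $t_0$, almost surely there is an $R$ such that, for all large $\kappa$,
\[\sgn(x)\,y^\kappa(x,t)\geq c|x|,\qquad\forall\,|x|\geq R,\ |t|\leq t_0.\]
\end{lem}
\begin{proof}
The values $y^\kappa(0,t)$ are bounded uniformly in $\kappa$ and $|t|\leq t_0$, since they converge uniformly. If $\sigma=-1$, then $\partial_xy^\kappa\geq1$, and there is nothing more to prove.

Suppose $\sigma=1$, and write $m=m_\lambda$. Choose a smooth periodic $g$ such that $\frac12g''(v)-\lambda g'(v)\sin v=\cos v-m$. For the $\lambda$-carrier $v$ of a Brownian path and $x\geq0$, It\^o's formula gives
\[\int_0^x(\cos v-m)=g(v(x))-g(v(0))-\int_0^xg'(v)\,dW.\]
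By the exponential martingale inequality, $\sup_{x\geq0}(\frac12mx-\int_0^x\cos v)$ has an exponential tail. Reversibility gives the corresponding statement for $x\leq0$. By a union bound over time steps and the Borel--Cantelli lemma, for all large $\kappa$ and $|t|\leq t_0$,
\[\sgn(x)\,y^\kappa(x,t)\geq\tfrac13m|x|,\qquad\forall\,|x|\geq\kappa/2.\]
If instead $R\leq|x|<\kappa/2$, choose a power of two $\kappa_1$ with $\kappa_1/2\leq|x|\leq\kappa_1$. For $R$ large, summing the bounds of Proposition \ref{cauchy} gives $|y^\kappa(x,t)-y^{\kappa_1}(x,t)|\leq1$. The claim follows with $c=m/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $v,y,z$ be the limits constructed in Subsection \ref{convsec}. The relations $\partial_xy=\cs v$ and $\partial_xz=\sn v$, and the first equation of \eqref{carrier}, pass to the limit. Lemma \ref{local} gives the required growth of $y$, and hence also the second condition of \eqref{carrier}.

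Given $\varphi$ and $t_0$, the same lemma provides a fixed interval $I$ outside which $y^\kappa$ stays at distance at least $1$ from the support of $\varphi$. Sum the expansion of Corollary \ref{same} over the steps between times $0$ and $t$. The translations do not affect the integrals, and the total error is $\Op(|I|\kappa^{-1/2})$. By locally uniform convergence, we obtain \eqref{weak} in integrated form. Its right-hand side is continuous in $t$, so the differential form holds as well.
\end{proof}

\subsection{Smooth solutions}\label{smoothsec}

We conclude by checking that Definition \ref{sol} is a formulation of the renormalised mKdV equation. The hypotheses below hold whenever $q$ is smooth with bounded derivatives and $\lambda>\sup|q|$. The equation for $v$ that appears in the proof is that of Calogero and Degasperis \cite{CD}.

\begin{prop}\label{smooth}
Let $q=\partial_xv+\lambda\sn v$, where $v$ is smooth, $v$ and all its derivatives are bounded, and $\inf\cs v>0$. Then there are smooth functions $y,z$ satisfying $\partial_xy=\cs v$, $\partial_xz=\sn v$ and \eqref{weak} if and only if, for some smooth $g:\R\to\R$,
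\[\partial_tq+\partial_x^3q+\tfrac{3\sigma}{2}q^2\partial_xq=g(t)\partial_xq.\]
\end{prop}
\begin{proof}
We denote partial derivatives by subscripts. For $w=y+\iota z$, write $w_t=(\mathcal{T}+\iota\mathcal{N})e^{\iota v}$. The left-hand side of \eqref{weak} is
\[\int\varphi(y)(z_ty_x-y_tz_x)\,dx=\int\varphi(y)\mathcal{N}\,dx.\]
Integrating by parts twice, $\int\varphi''(y)\cs v\sn v\,dx=\int\varphi(y)v_{xx}\,dx$. Since $y(\cdot,t)$ is a diffeomorphism, \eqref{weak} is equivalent to
\[\mathcal{N}=-v_{xx}+\lambda^2(\cs v-1)\sn v.\]
A function $w$ with $w_x=e^{\iota v}$ and this time derivative exists if and only if
\[\mathcal{T}_x=\sigma v_x\mathcal{N},\qquad v_t=\mathcal{N}_x+v_x\mathcal{T}.\]
The first equation says that $\mathcal{T}=g(t)-\frac\sigma2v_x^2-\frac12\lambda^2(\cs v-1)^2$ for some $g$. The second then becomes $E=0$, where
\[E:=v_t+v_{xxx}+\tfrac\sigma2v_x^3+\tfrac{3\sigma}2\lambda^2v_x\sn^2v-g(t)v_x.\]
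Direct differentiation shows that
\[(\partial_x+\lambda\cs v)E=q_t+q_{xxx}+\tfrac{3\sigma}2q^2q_x-g(t)q_x.\]
Since $\inf\cs v>0$, the only solution of $(\partial_x+\lambda\cs v)E=0$ that is bounded in $x$ is zero. This proves the equivalence.
\end{proof}

\end{document}
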